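\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Classification of nonnegative solutions]{Classification of nonnegative solutions\\ of a convection--diffusion equation}
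\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify all nonnegative solutions of $u_t-\Delta u+\partial_{x_1}(u^q)=0$ in $\R^N\times(0,T)$ for $1<q<(N+1)/(N-1)$, with no assumption at spatial infinity or at $t=0$. Every solution has an initial trace, which may be infinite on a closed set. The trace determines the solution, and the traces that occur are described explicitly. In particular, we obtain a list of all nonnegative self-similar profiles. The proof rests on a Harnack inequality for the equation.

The range of exponents is optimal. For $q\geq(N+1)/(N-1)$, a nontrivial nonnegative solution starts from the zero datum. For $(N+1)/(N-1)<q\leq3$, every scale-invariant datum with bounded angular part gives rise to two self-similar solutions, one with a bounded profile and one with an unbounded profile.
\end{abstract}

\keywords{Convection--diffusion equation; Widder theory; initial trace; Harnack inequality; self-similar solution; nonuniqueness.}
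\subjclass[2020]{Primary 35K58; Secondary 35A02, 35B45, 35C06, 35K15}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of the problem and a summary of the results}

We study the convection--diffusion equation
\begin{equation}\label{eq}
u_t-\Delta u+\partial_{x_1}\bigl(|u|^{q-1}u\bigr)=0,\qquad x\in\R^N,\quad 0<t<T,
\end{equation}
where $q>1$. Put $a=1/(q-1)$. The scaling $u_\lambda(x,t)=\lambda^au(\lambda x,\lambda^2t)$ maps solutions to solutions. Its fixed points are the self-similar solutions $t^{-a/2}U(x/\sqrt t)$, whose profiles solve
\begin{equation}\label{profile}
-\Delta U-\tfrac12x\cdot\nabla U-\tfrac a2U+\partial_{x_1}\bigl(|U|^{q-1}U\bigr)=0\qquad\text{in }\R^N.
\end{equation}
Zheng, Pilarczyk, Karch and Cannone \cite{ZPKC} recently constructed a self-similar solution for every datum
\begin{equation}\label{hom}
u_0(x)=|x|^{-a}\,C(x/|x|),\qquad C\in L^\infty(\mathbb S^{N-1}),
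\end{equation}
provided that $q>1+1/N$ and $(N-2)q<N$. They regard \eqref{eq} as a scalar model for the large self-similar Navier--Stokes flows of Jia and \v Sver\'ak \cite{JS14}. Much of the interest in those flows comes from the question whether a large singular datum determines the solution \cite{JS15}.

Here we ask this question for \eqref{eq}, for arbitrary data. Which initial states produce a solution, and when is that solution unique? A sign condition is needed, since every solution of the heat equation in $(x_2,\dots,x_N)$ solves \eqref{eq}, including Tychonoff's example. For nonnegative solutions the answer depends on the exponent
\[
q_*=\frac{N+1}{N-1}\qquad(q_*=\infty\text{ if }N=1).
\]
If $q<q_*$, nonnegative solutions correspond one to one to an explicit class of initial traces (Theorem~\ref{main}). This also describes all nonnegative solutions of \eqref{profile}. If $q\geq q_*$, the datum does not determine the solution, and for $q>q_*$ this happens already among self-similar solutions (Theorem~\ref{non}). For instance, for the viscous Burgers equation ($q=2$), nonnegative solutions are determined by their data if and only if $N\leq2$.

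\subsection{Related results}

Widder \cite{W44} proved that a nonnegative solution of the heat equation is determined by its initial measure, which may have Gaussian growth; see \cite{A68} for several dimensions. The corresponding theory for the porous medium equation is due to Aronson and Caffarelli \cite{AC83}, B\'enilan, Crandall and Pierre \cite{BCP84}, and Dahlberg and Kenig \cite{DK84}. Traces that are infinite on a closed set were used by Marcus and V\'eron \cite{MV99} for the heat equation with absorption, and by Chasseigne and V\'azquez \cite{CV02} for fast diffusion. We use their notion of trace. For \eqref{eq} with $N=1$ and $q=2$, the Hopf--Cole transformation \cite{H50} reduces the problem to Widder's theorem. We know of no earlier classification in any other case.

Most work on singular data for \eqref{eq} concerns the Dirac mass, because of its role in the large-time behavior \cite{EZ91}. Source-type solutions were studied in \cite{AEZ90,EVZ93,C96,EIQ}. The exponent $q_*$ appears there as the threshold for their existence; see Escobedo, V\'azquez and Zuazua \cite{EVZ93} and Baek and Kwak \cite{BK97}. For $N=1$, De Nitti, Ignat and Quir\'os \cite{DIQ} prove uniqueness for locally integrable data among solutions with $\|u(t)\|_\infty\leq Ct^{-\alpha}$, $\alpha<1/q$. Growing data were considered by Gladkov \cite{G95} for one-dimensional filtration with convection. Da Lio and Ley \cite{DL11} prove uniqueness for convex Hamilton--Jacobi equations within classes of prescribed growth.

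Several of our tools have known antecedents. Integrating in $x_1$ and comparing shifted primitives is the method of \cite{LP84,EVZ93,EIQ} for source-type solutions. Lemma~\ref{bern} is a local Bernstein estimate, related to the gradient bounds in \cite{BL99}. Lemma~\ref{smooth} uses a doubling argument as in \cite{PQS07}. Our nonuniqueness is inherited from the equation $v_t-\Delta v=v^q$ in $N-1$ variables, whose Fujita exponent is $q_*$. Positive solutions of that equation with zero datum were found by Haraux and Weissler \cite{HW82} above the Fujita exponent, and by Torebek \cite{T26} at it.

\subsection{Notation}

We set $s=-x_1$ and $y=(x_2,\dots,x_N)\in\R^d$, where $d=N-1$. From now on points are written as $x=(s,y)$. With $\cH=\partial_t-\Delta$ and $F(u)=|u|^{q-1}u$, equation \eqref{eq} reads
\[
\cH u=\partial_sF(u).
\]
Mass is carried towards $s=-\infty$, so \emph{upstream} means towards larger $s$. We write $q'=q/(q-1)=1+a=qa$. Note that
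\[
q<q_*\iff d<2a .
\]
The open ball in $\R^d$ is $B_r(y)$, with $B_r=B_r(0)$, and
\[
\Pi_r(\sigma,y)=[\sigma,2\sigma]\times B_r(y),\qquad \langle y\rangle=(1+|y|^2)^{1/2}.
\]
For $N=1$ the variable $y$ is absent. A \emph{solution} is a classical $C^{2,1}$ solution, with no growth restriction. The letters $C$ and $c$ denote positive constants that may change between formulas. Standard facts on bounded solutions are listed in the Appendix.

\section{Main results}

Let $S\subset\R^N$ be closed and let $\mu$ be a nonnegative Radon measure on $\R^N\setminus S$. A nonnegative solution $u$ has \emph{initial trace} $(S,\mu)$ if, as $t\to0$,
\[
\int u(x,t)\vf(x)\ud x\to\int\vf\ud\mu\qquad\text{and}\qquad\int_Ou(x,t)\ud x\to\infty
\]
for every $\vf\in C_c(\R^N\setminus S)$ and every open set $O$ that meets $S$. We call the pair $(S,\mu)$ \emph{admissible} if it has the following two properties.
\begin{itemize}
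\item[(A1)] If $(s,y)\in S$ and $s'<s$, then $(s',y)\in S$.
\item[(A2)] There are $A,L\geq1$ such that, for all $y\in\R^d$ and all $\sigma\geq Le^{A|y|^2}$,
\[
\Pi_1(\sigma,y)\cap S=\emptyset\qquad\text{and}\qquad\mu\bigl(\Pi_1(\sigma,y)\bigr)\leq A\sigma^{q'}.
\]
\end{itemize}

\begin{theorem}\label{main}
Let $N\geq1$ and $1<q<q_*$.
\begin{itemize}
\item[(i)] Every nonnegative solution of \eqref{eq} in $\R^N\times(0,T)$ has an initial trace. This trace is admissible, with $A=A(N,q,T)$.
\item[(ii)] Two nonnegative solutions in $\R^N\times(0,T)$ with the same initial trace coincide.
\item[(iii)] Every admissible pair is the initial trace of a nonnegative solution in $\R^N\times(0,T)$, for some $T=T(N,q,A)>0$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Let $1<q<q_*$. The initial trace of $t^{-a/2}U(x/\sqrt t)$ defines a bijection between the nonnegative solutions $U\in C^2(\R^N)$ of \eqref{profile} and the pairs $(S,\mu)$ that satisfy \textup{(A1)} and
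\[
(1,0)\notin S,\qquad \lambda S=S,\qquad\mu(\lambda E)=\lambda^{N-a}\mu(E)
\]
for all $\lambda>0$ and all Borel sets $E\subset\R^N\setminus S$. Every nonnegative solution of \eqref{eq} with such a trace is self-similar.
\end{corollary}

Part (ii) of Theorem~\ref{main} is false for every other exponent.

\begin{theorem}\label{non}
Let $N\geq2$ and $q\geq q_*$. Let $u_0$ be measurable with $|u_0(x)|\leq C|x|^{-a}$. If $q>3$, assume that $u_0=0$. Then, for some $T>0$, equation \eqref{eq} has two distinct solutions $u^0\leq u$ that converge to $u_0$ in $L^1_{\rm loc}(\R^N)$ as $t\to0$. They are nonnegative if $u_0\geq0$.

If $q>q_*$, then $T=\infty$. If, in addition, $u_0$ has the form \eqref{hom}, then both solutions are self-similar.
\end{theorem}

In Section~\ref{sec:est} we show that a large mass located upstream of a point forces the solution to be large at that point later. This gives a Harnack inequality, and with it growth bounds for every nonnegative solution. In Section~\ref{sec:proof} we prove Theorem~\ref{main}. Uniqueness follows from a maximum principle for the difference of two shifted primitives. Near $S$ this difference is only known to be bounded by a negative power of $t$. The drift there is at least of order $1/t$ and has a favorable sign, which removes the singularity. In Section~\ref{sec:non} we turn a solution $v(y,t)$ of $v_t-\Delta v=v^q$ into a solution of \eqref{eq} whose primitive behaves like $(s/q')^{q'}v(y,t)$ far upstream.

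\begin{remark}
Condition (A2) places no restriction on the half-space $s\leq0$. For example, a locally integrable $u_0\geq0$ is admissible if $u_0\leq C(s^a+e^{C|y|^2})$ for $s>0$. If $S=\emptyset$ and $\mu=\mathrm ds\otimes\mu_0$, then (A2) says that $\mu_0(B_1(y))\leq Ce^{C|y|^2}$, which is Widder's condition.
\end{remark}

\begin{remark}
For $N\geq3$, Theorem~\ref{non} applies to all data \eqref{hom} and to all exponents $q\geq q_*$ considered in \cite{ZPKC}. The second solution receives mass from $s=+\infty$ and is unbounded in $x$. Thus it lies outside the class used in \cite{ZPKC}. We do not classify solutions when $q\geq q_*$.
\end{remark}

\section{A priori estimates}\label{sec:est}

\subsection{Rescaled equation and potentials}

We need estimates that are uniform in $\ve\in(0,1]$ for the equation
\begin{equation}\label{eqe}
\cH_\ve u=\partial_sF(u),\qquad\cH_\ve=\partial_t-\ve\partial_s^2-\Delta_y .
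\end{equation}
This family is invariant under translations and under the maps
\begin{equation}\label{scale}
u\mapsto(r^2/\ell)^a\,u(\ell s,ry,r^2t),\qquad 0<r\leq\ell,
\end{equation}
which replace $\ve$ by $\ve r^2/\ell^2$. No constant in this section depends on $\ve$.

A \emph{potential} of a solution $u$ is a $C^{2,1}$ function $z$ such that
\[
z_s=u,\qquad\cH_\ve z=F(u).
\]
To construct one, take a smooth $\chi(s,y)\in[0,1]$ that equals $1$ for large negative $s$ and $0$ for large positive $s$, locally uniformly in $y$. Put
\[
z^\chi(s,y,t)=\int_\R\bigl(\mathbf 1_{\{\xi<s\}}-\chi(\xi,y)\bigr)u(\xi,y,t)\ud\xi .
\]
Integration by parts gives $\cH_\ve z^\chi=F(u)+f_0+\dv_yf_1$, where
\begin{equation}\label{f}
f_0=\int_\R\bigl(\chi_sF(u)-(\ve\chi_{ss}+\Delta_y\chi)u\bigr)\ud s,\qquad f_1=2\int_\R u\nabla_y\chi\ud s .
\end{equation}
Hence $z^\chi-p$ is a potential whenever $p=p(y,t)$ solves
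\begin{equation}\label{p}
p_t-\Delta_yp=f_0+\dv_yf_1 .
\end{equation}
The linearized operator $\cL=\cH_\ve-q|u|^{q-1}\partial_s$ satisfies
\begin{equation}\label{L}
\cL u=0,\qquad\cL z=-(q-1)F(u).
\end{equation}

We also use the Keller--Osserman barrier
\[
Y(y,t)=\Lambda\bigl((1-|y|^2)^{-2a}+t^{-a}\bigr),\qquad|y|<1,\quad t>0 .
\]
Since $qa=a+1$, it satisfies
\begin{equation}\label{Y}
Y\geq\Lambda,\qquad Y+|\cH_\ve Y|\leq C\Lambda^{1-q}Y^q .
\end{equation}
Finally, $Q_\rho=[-\rho,\rho]\times\overline B_\rho\times[1-\rho^2,1]$.

\subsection{Upper estimates}

\begin{lemma}\label{bern}
Let $q>1$ and let $u$ solve \eqref{eqe} in $Q_1$, with potential $z$. Then $u(0,0,1)\leq C_0(1+\osc_{Q_1}z)$, where $C_0=C_0(N,q)$.
\end{lemma}

\begin{proof}
Assume that $\max_{Q_1}z=0$. Let $\phi=(1-s^2)^m$, where $m\geq2$ and $m>a$. Choose $K$ such that $K(q-1)=q\|\phi'\|_\infty+2$. It suffices to show that
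\[
\Phi=\phi u+Kz-Y\leq0
\]
for some $\Lambda=\Lambda(N,q)\geq1$. Otherwise $\Phi$ has a positive maximum at a point with $|s|<1$, $|y|<1$ and $t>0$. At this point $\phi u>Y\geq1$ and $\phi u_s=-(\phi'+K)u$. Therefore
\[
|\phi'u_s|\leq C\phi^{-1/m}u\leq Cu^{1+1/m}.
\]
By \eqref{L} and \eqref{Y},
\begin{align*}
0\leq\cL\Phi&=-\ve\phi''u-2\ve\phi'u_s-\bigl(q\phi'+K(q-1)\bigr)u^q-\cH_\ve Y\\
&\leq Cu^{1+1/m}-2u^q+C\Lambda^{1-q}u^q .
\end{align*}
Since $u\geq\Lambda$ and $1+1/m<q$, this is impossible for large $\Lambda$.
\end{proof}

\begin{lemma}\label{small}
Let $M_0=2C_0+1$. There is $\eta_0=\eta_0(N,q)>0$ such that every solution of \eqref{eqe} in $Q_3$ with $0\leq u\leq2M_0$ and $u(0,0,1)=M_0$ satisfies $\int_{Q_3}u\geq\eta_0$.
\end{lemma}

\begin{proof}
Take $0\leq\psi\in C_c^\infty(-3,3)$ with $\psi=1$ on $[-1,1]$, and put $w=\int u\psi\ud s$. Both $w$ and
\[
w_t-\Delta_yw=\int(\ve u\psi''-u^q\psi')\ud s
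\]
are bounded by $C(N,q)$. Hence $w$ is uniformly H\"older continuous in $D=\overline B_2\times[-3,1]$. If $\int_{Q_3}u$ is small, then so is $\sup_Dw$.

Take $\chi=\chi(s)$ with $\supp\chi'\subset[-1,1]$. Then $|z^\chi|\leq w$ for $|s|\leq1$, $|f_0|\leq Cw$ and $f_1=0$. Solve \eqref{p} in $D$ with zero data on the parabolic boundary. We obtain a potential with $\osc_{Q_1}z\leq C\sup_Dw\leq1$. Lemma~\ref{bern} gives $u(0,0,1)\leq2C_0$, a contradiction.
\end{proof}

From here to the end of Section~\ref{sec:proof} we assume that $q<q_*$. Since $d+2<2q'$, we can fix $\theta=\theta(N,q)$ with
\[
\max\Bigl\{\frac12,\frac{d+2}{2q'}\Bigr\}<\theta<1 .
\]

\begin{lemma}\label{smooth}
Let $\Omega\subset\R^N$ be open, $\mathcal K\subset\Omega$ compact and $\tau\leq1$. Let $u\geq0$ solve \eqref{eqe} in $\Omega\times(0,\tau]$, with $\int_\Omega u(t)\leq M$ for all $t$. Then
\[
u^{q-1}\leq Ct^{-\theta}\qquad\text{in }\mathcal K\times(0,\tau],
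\]
where $C$ depends only on $N$, $q$, $M$ and $\dist(\mathcal K,\partial\Omega)$.
\end{lemma}

\begin{proof}
For a point $P=(s_P,y_P,t_P)$ with $u(P)>0$, define $r=r(P)$ by $u(P)=M_0r^{-2a\theta}$. Put $\ell=r^{2-2\theta}$ and
\[
Q(P)=\{|s-s_P|\leq3\ell,\ |y-y_P|\leq3r,\ 0\leq t_P-t\leq9r^2\}.
\]
We must show that $r(P)\geq c\sqrt{t_P}$ on $\mathcal K\times(0,\tau]$. Suppose that this fails at $P_0$, with a small $c$. As long as possible, choose $P_{j+1}\in Q(P_j)$ with $u(P_{j+1})>2u(P_j)$. The radii $r(P_j)$ decrease geometrically. Hence, for small $c$, all the cylinders lie in one compact subset of $\Omega\times(0,\tau]$. As $u$ is bounded there, the process stops at a point $P$ with $r=r(P)\leq c$ and $u\leq2u(P)$ in $Q(P)$.

We have $r\leq\ell$ and $(r^2/\ell)^au(P)=M_0$. After the scaling \eqref{scale}, Lemma~\ref{small} gives
\[
\eta_0\leq r^{2a\theta}\ell^{-1}r^{-d-2}\int_{Q(P)}u\leq9Mr^{2q'\theta-d-2}.
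\]
The last exponent is positive, so this is false for small $c$.
\end{proof}

A bound on one box controls the solution downstream of it.

\begin{lemma}\label{down}
Let $\tau\leq1\leq\sigma$. Let $u\geq0$ solve \eqref{eq} in $\R^N\times(0,\tau]$, with $\int_{\Pi_2(\sigma,y_0)}u(t)\leq M\sigma^{q'}$ for all $t$. Then, with $C=C(N,q,M)$,
\[
u(\tfrac32\sigma,y_0,t)^{q-1}\leq C\sigma t^{-\theta},\qquad u(s,y_0,t)^{q-1}\leq C\sigma t^{-1}\quad\text{for }|s|\leq\sigma .
\]
\end{lemma}

\begin{proof}
By \eqref{scale} with $r=1$ and $\ell=\sigma$, we may consider \eqref{eqe} with $\sigma=1$ and $y_0=0$. Lemma~\ref{smooth} gives $u^{q-1}\leq Ct^{-\theta}$ on $\{3/2\}\times B_1$, which contains the first bound.

For $t_0>0$, let $\bar u=(s+2)^{-a}Y(y,t-t_0)$ in $(-2,3/2]\times B_1\times(t_0,\tau]$. By \eqref{Y},
\[
\cH_\ve\bar u-\partial_s\bar u^q\geq(q'-C\Lambda^{1-q})(s+2)^{-a-2}Y^q .
\]
For large $\Lambda=\Lambda(N,q,M)$, the function $\bar u$ is a strict supersolution and exceeds $u$ at $s=3/2$. It tends to infinity on the rest of the parabolic boundary. A first contact point is therefore impossible, and $u<\bar u$. Now let $t_0\to0$.
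\end{proof}

\subsection{Lower estimate and Harnack inequality}

The next lemma is the central estimate of the paper.

\begin{lemma}\label{lower}
For every $R\geq1$ there are $A_R,c_R>0$, depending also on $N$ and $q$, with the following property. Let $u\geq0$ solve \eqref{eq} in $\R^N\times[t_0,t_0+r^2]$, and let $\sigma\geq r$. If
\[
\int_{\Pi_{Rr}(\sigma,y_0)}u(t_0)>A_R\,\sigma^{q'}r^{d-2a},
\]
then $u(0,y_0,t_0+r^2)^{q-1}\geq c_R\,\sigma/r^2$.
\end{lemma}

\begin{proof}
By \eqref{scale} we may consider \eqref{eqe} with $r=\sigma=1$, $y_0=0$ and $t_0=0$. Write $A=A_R\geq1$. Choose a smooth $w_0$ of mass $A$, compactly supported in $\Pi_R(1,0)$, with $0\leq w_0\leq u(0)$. Let $w$ be the bounded solution with datum $w_0$. In Kato's inequality
\[
\cH_\ve(w-u)_+\leq\partial_s(w^q-u^q)_+ ,
\]
both positive parts are dominated by a multiple of the integrable function $w$. We may therefore integrate over $\R^N$, and we get $w\leq u$. It remains to bound $w(0,0,1)$ from below.

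Put $z=\int_{-\infty}^sw\ud\xi$ and $h(y,t)=\int_\R w\ud s$. Then $z$ is a potential of $w$, $0\leq z\leq h$, and $h$ solves the heat equation in $\R^d$. In particular,
\begin{equation}\label{h}
\|h(t)\|_\infty\leq At^{-d/2},\qquad h(0,1)\geq(4\pi)^{-d/2}e^{-R^2/4}A .
\end{equation}

\medskip\noindent
\textit{Step 1: Most of the mass crosses $s=0$.}
Rescale with $r=1/2$ and $\ell=A^{1/q'}$ around any point of $\{t=1\}$. The potential is multiplied by $r^{2a}\ell^{-q'}$, so its oscillation becomes bounded by $C(N,q)$. Lemma~\ref{bern} gives $w(\cdot,1)\leq CA^{1/q}$.

The function $h-z$ satisfies $\cH_\ve(h-z)\leq0$ and is initially at most $h\mathbf 1_{\{s\leq2\}}$. The heat kernel in $s$ has variance $2\ve\leq2$ at $t=1$. By Chebyshev's inequality, $h-z\leq h/8$ at $s=6$, $t=1$. Hence $h-z\leq h/8+6CA^{1/q}$ at $s=0$, $t=1$. By \eqref{h}, we can fix $A$ so large that
\begin{equation}\label{cross}
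z(0,0,1)\geq\tfrac34h(0,1).
\end{equation}

\medskip\noindent
\textit{Step 2: A pointwise bound.}
Let $\kappa(s,t)$ be the bounded solution of $\kappa_t=\ve\kappa_{ss}$ with $\kappa(s,0)=\min\{1,s_+\}$. Then $0\leq\kappa_s\leq1$ and $\kappa(0,1)\leq1/2$. The function $P=z-h\kappa$ is nonpositive at $t=0$. Let $\cL$ be the operator linearized at $w$, and put
\[
\gamma=\min\{1,q-1\},\qquad V=w^\gamma h^{1-\gamma}.
\]
By \eqref{L},
\[
\cL P=-(q-1)w^q+qw^{q-1}h\kappa_s\leq qw^{q-1}h\,\mathbf 1_{\{w\leq q'h\}}\leq C_1h^{q-1}V .
\]
Since $\cL w=\cL h=0$ and $V$ is a concave function of $(w,h)$, we have $\cL V\geq0$. Let
\[
\beta(t)=C_1\int_0^t\|h(\tau)\|_\infty^{q-1}\ud\tau .
\]
Then $\cL(P-\beta V)\leq0$. The function $P-\beta V$ and the drift are bounded, so the maximum principle gives $P\leq\beta V$. Because $d(q-1)<2$, \eqref{h} implies $\beta(1)\leq CA^{q-1}$. At the point $(0,0,1)$, \eqref{cross} now yields
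\[
\tfrac14h\leq CA^{q-1}w^\gamma h^{1-\gamma}.
\]
Together with \eqref{h}, this is the required lower bound.
\end{proof}

\begin{theorem}[Harnack inequality]\label{harnack}
Let $1<q<q_*$ and let $u\geq0$ solve \eqref{eq} in $\R^N\times(0,T)$. If $2r^2\leq t_0<T$ and $|y-y_0|\leq r$, then, for all $s,s_0\in\R$,
\[
u(s,y,t_0-r^2)\leq C(N,q)\Bigl(u(s_0,y_0,t_0)+\frac1{r^a}+\frac{|s-s_0|^a}{r^{2a}}\Bigr).
\]
\end{theorem}

\begin{proof}
We may assume that $r=1$ and $s_0=0$. Let
\[
\sigma_0=2+2c_3^{-1}u(0,y_0,t_0)^{q-1}.
\]
For $\sigma\geq\sigma_0$, $R=3$ and a time lag in $[1,2)$, the conclusion of Lemma~\ref{lower} is false at $(0,y_0,t_0)$. Hence
\begin{equation}\label{mass}
\int_{\Pi_3(\sigma,y_0)}u(t)\leq A_3\sigma^{q'}\qquad\text{for }\sigma\geq\sigma_0,\quad t_0-2<t\leq t_0-1 .
\end{equation}
Since $B_2(y)\subset B_3(y_0)$, Lemma~\ref{down} applies on this time interval, with center $y$ and $\sigma=\sigma_0+|s|$.
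\end{proof}

\begin{lemma}\label{growth}
There is $A=A(N,q)\geq1$ with the following property. For every nonnegative solution in $\R^N\times(0,T)$ with $T>3$, there is $L\geq1$ such that, with $g(y)=Le^{A|y|^2}$ and for $0<t\leq1$,
\begin{align}
\int_{\Pi_3(\sigma,y)}u(t)&\leq A\sigma^{q'}&&\text{if }\sigma\geq g(y)/2,\label{g1}\\
u(s,y,t)^{q-1}&\leq Cst^{-\theta}&&\text{if }s\geq g(y),\label{g2}\\
u(s,y,t)^{q-1}&\leq C\bigl(g(y)+|s|\bigr)t^{-1}&&\text{for all }s.\label{g3}
\end{align}
\end{lemma}

\begin{proof}
Let $n=\lceil\langle y\rangle^2\rceil$. Apply Theorem~\ref{harnack} $n$ times, with $r^2=1/n$, along the segment from $(0,0,3)$ to $(0,y,2)$. This gives
\[
u(0,y,2)\leq C^n\bigl(u(0,0,3)+n^{a/2}\bigr).
\]
Now \eqref{g1} follows from \eqref{mass} with $t_0=2$. Lemma~\ref{down}, with $\sigma=2s/3$ and with $\sigma=g(y)+|s|$, gives \eqref{g2} and \eqref{g3}.
\end{proof}

\section{Proof of the classification}\label{sec:proof}

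\subsection{Existence of the initial trace}

We prove Theorem~\ref{main}(i), first for $T>3$. Let $S$ be the closed set of points such that $\limsup_{t\to0}\int_Ou(t)=\infty$ for each of their neighborhoods $O$. By Lemma~\ref{smooth}, for every compact $\mathcal K\subset\R^N\setminus S$ and $t\leq1$,
\begin{equation}\label{off}
\int_{\mathcal K}u(t)\leq C,\qquad\sup_{\mathcal K}u(t)^{q-1}\leq Ct^{-\theta}.
\end{equation}
Thus $|\frac{\mathrm d}{\mathrm dt}\int u\vf|\leq Ct^{-\theta}$ for $\vf\in C_c^\infty(\R^N\setminus S)$. It follows that $u(t)$ converges on $\R^N\setminus S$ to a Radon measure $\mu$.

We claim that, for $(s_0,y_0)\in S$ and $R\geq1$,
\begin{equation}\label{near}
u(s,y,t)^{q-1}\geq\frac{c_R(s_0-s)}{2t}\qquad\text{if }|y-y_0|<R\sqrt t,\quad s\leq s_0-2\sqrt t .
\end{equation}
Put $r=\sqrt t$ and $\sigma=\frac23(s_0-s)\geq r$. The box $[s+\sigma,s+2\sigma]\times B_{Rr}(y)$ is a neighborhood of $(s_0,y_0)$. Its mass therefore tends to infinity along a sequence $t_n\to0$. Lemma~\ref{lower}, translated in $s$, bounds $u(s,y,t_n+t)$ from below, and \eqref{near} follows as $n\to\infty$.

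Let $O$ be an open set that meets the ray $(-\infty,s_0]\times\{y_0\}$. By \eqref{near}, $\int_Ou(t)\geq ct^{d/2-a}$ for small $t$, and this tends to infinity. Hence $(S,\mu)$ is the initial trace of $u$, and (A1) holds.

By \eqref{g1}, $S\subset\{s<g(y)\}$. For $\sigma\geq g(y)$, the box $\Pi_1(\sigma,y)$ lies in the interior of $\Pi_3(3\sigma/4,y)\cup\Pi_3(3\sigma/2,y)$. So \eqref{g1} gives (A2), with a larger $A=A(N,q)$. If $T\leq3$, apply this to $u_\lambda$ with $\lambda^2=T/4$, and cover $B_1(y)$ by a bounded number of balls of radius $\lambda$. \qed

\subsection{Uniqueness}

We prove Theorem~\ref{main}(ii). Let $u$ and $\tilde u$ have the same trace $(S,\mu)$. It suffices to show that they agree for small $t$. Indeed, if they agree up to a time $t^*<T$, their translates by $t^*$ again have equal traces. By scaling we may assume that $T>3$, and we take one function $g$ in Lemma~\ref{growth} for both solutions.

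\medskip\noindent
\textit{Step 1: Choice of potentials.}
We construct potentials $z,\tilde z$ on an interval $0<t\leq T_0\leq1$ such that, for some $\nu>0$,
\begin{gather}
|z|+|\tilde z|\leq Ct^{-\nu}(1+|s|)^{q'}e^{C|y|^2},\label{z1}\\
z(t)-\tilde z(t)\to0\quad\text{in }L^1_{\rm loc}(\R^N\setminus S)\quad\text{as }t\to0 .\label{z2}
\end{gather}
Take $\chi=\chi_0(s/g(y))$, where $\chi_0=1$ on $(-\infty,1]$ and $\chi_0=0$ on $[2,\infty)$. The first and second derivatives of $\chi$ are bounded by $C\langle y\rangle^2$ and supported in $\{g\leq s\leq2g\}$. The part of this set over $B_1(y)$ is covered by $C\langle y\rangle$ boxes from \eqref{g1}. By \eqref{g1} and \eqref{g2}, the functions \eqref{f} satisfy
\[
\int_{B_1(y)}\bigl(t^\theta|f_0|+|f_1|\bigr)\leq Ce^{C|y|^2},\qquad|f_0|+|f_1|\leq Ct^{-q'}e^{C|y|^2}.
\]
For small $T_0$ we may thus define
\[
p(t)=\int_0^te^{(t-\tau)\Delta}(f_0+\dv_yf_1)(\tau)\ud\tau .
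\]
Using the integral bounds for $\tau<t/2$ and the pointwise bounds for $\tau>t/2$, we get $|p|\leq Ct^{-\nu}e^{C|y|^2}$. The integral bounds alone give $p(t)=O(t^{1-\theta})$ in $L^1_{\rm loc}(\R^d)$. Put $z=z^\chi-p$, and define $\tilde z$ in the same way. Then \eqref{z1} follows from \eqref{g3}.

For $\vf\in C_c(\R^N\setminus S)$, Fubini's theorem gives $\int z^\chi\vf=\int u\vf^*$, where $\vf^*$ is continuous and compactly supported. Each point of $\supp\vf^*$ lies in $\{s\geq g(y)\}$, or in $\supp\vf$, or upstream of a point of $\supp\vf$. By (A1), $\vf^*\in C_c(\R^N\setminus S)$. Hence $\zeta_0=z-\tilde z$ is bounded in $L^1_{\rm loc}(\R^N\setminus S)$ and tends to zero weakly there. For smooth $\vf$,
\[
\cH(\vf\zeta_0)=\vf(u^q-\tilde u^q)+\zeta_0\Delta\vf-2\dv(\zeta_0\nabla\vf).
\]
Duhamel's formula and \eqref{off} give $\|\vf\zeta_0(t)\|_1\leq Ct^{1-\theta}$. This proves \eqref{z2}.

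\medskip\noindent
\textit{Step 2: The shifted difference.}
For $0<\alpha<1$, put
\[
\zeta(s,y,t)=z(s-\alpha,y,t)-\tilde z(s,y,t).
\]
We shall prove that $\zeta\leq0$ on a time interval independent of $\alpha$. Letting $\alpha\to0$ and exchanging the two solutions then gives $z=\tilde z$, and so $u=\tilde u$.

We have $\cH\zeta=b\zeta_s$, where the difference quotient $b$ satisfies
\begin{equation}\label{b}
u(s-\alpha,y,t)^{q-1}\leq b\leq q\max\{u(s-\alpha,y,t),\tilde u(s,y,t)\}^{q-1}.
\end{equation}
In particular $b\geq0$, and $b\leq Cst^{-\theta}$ for $s\geq2g(y)$ by \eqref{g2}.

Let $W(x,t)\geq0$ be continuous, smooth where positive, and supported in a fixed compact set in $x$. Put $\Theta(t)=\max_xW\zeta_+$ and $\omega=\log W$. If $\Theta(t)>0$, then $\nabla\log\zeta=-\nabla\omega$ and $\Delta\log\zeta\leq-\Delta\omega$ at a maximum point. Therefore
\begin{equation}\label{N}
\Theta'\leq\Theta\,\cN[W],\qquad\cN[W]=\cH\omega+|\nabla\omega|^2-b\,\omega_s ,
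\end{equation}
where $\Theta'$ is the upper left Dini derivative and $\cN[W]$ is evaluated at that point.

Set $\delta=(1-\theta)/4$ and fix an integer $k\geq3$ with $k\delta\geq\nu+1$. Errors caused by cutoff functions will be handled by the elementary inequality
\begin{equation}\label{split}
t^{-\theta}\psi^{m-2}\leq t^{2\delta-1}\bigl(\psi^m+t^{m\delta}\bigr),\qquad\psi\geq0,\quad m\geq2 .
\end{equation}

\medskip\noindent
\textit{Step 3: $\zeta_+(t)\to0$ locally uniformly in $\R^N\setminus S$.}
Let $I\times B$ be a box that is relatively compact in $\R^N\setminus S$. Since $\zeta$ is nonincreasing in $\alpha$, we may assume in this step that $(I+[-\alpha,0])\times B$ is also relatively compact there. Then $b\leq Ct^{-\theta}$ in $I\times B$. For $\psi\in C_c^\infty(I)$ with $0\leq\psi\leq1$, put
\[
Z(y,t)=\max_s\psi(s)^k\zeta_+(s,y,t).
\]
As $z$ and $\tilde z$ are nondecreasing in $s$, we have $\zeta(s)\leq\alpha^{-1}\int_{s-\alpha}^s\zeta_0\ud\xi$. By \eqref{z2}, $Z(t)\to0$ in $L^1(B)$.

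Where $Z>0$, the first and second order conditions at a maximizing $s$ give
\[
\psi^k(\zeta_t-\Delta_y\zeta)=\psi^k(\zeta_{ss}+b\zeta_s)\leq Ct^{-\theta}\psi^{k-2}\zeta\leq Ct^{2\delta-1}Z+C .
\]
Here we used \eqref{split} and \eqref{z1}. Consequently, for large $C$, the continuous function $(e^{-Ct^{2\delta}}Z-Ct)_+$ is a subsolution of the heat equation in $B\times(0,T_0)$, in the viscosity sense and hence in distributions. It tends to zero in $L^1(B)$, so its extension by zero to $t<0$ is still a subsolution. The local $L^1$--$L^\infty$ estimate for subsolutions shows that it tends to zero locally uniformly. The same is then true of $Z$.

\medskip\noindent
\textit{Step 4: $\zeta_+(t)\to0$ locally uniformly in $\R^N$.}
Assume that $S\neq\emptyset$, and put
\[
D=\min\{1,\dist(\cdot,S)\},\qquad\rho=\sqrt t+e^{t\Delta}D,\qquad\rho_\eta=(\rho-\eta)_+ .
\]
By (A1), $D$ is nondecreasing in $s$. Thus
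\[
\rho_s\geq0,\quad|\nabla\rho|\leq1,\quad\cH\rho=\frac1{2\sqrt t},\quad\sqrt t\leq\rho\leq2,\quad|\rho-D|\leq C\sqrt t .
\]
Given a compact set, choose $\psi=\psi_1(s)\psi_2(y)\in C_c^\infty(\R^N)$, $0\leq\psi\leq1$, equal to $1$ on that set and such that $\psi_s\geq0$ for $s\leq2g(y)$. Then $-b\psi_s\leq Ct^{-\theta}$. For $\eta,\lambda\geq0$ and $m\geq k$, we obtain
\begin{equation}\label{NW}
\cN\bigl[\psi^m\rho_\eta^ke^{\lambda s}\bigr]\leq\frac k{2\sqrt t\,\rho_\eta}+\frac{4k^2}{\rho_\eta^2}-\lambda b+Ct^{-\theta}\psi^{-2},
\end{equation}
with $C$ independent of $\eta$. We use this estimate twice.

First take $W=(\psi\rho_\eta)^k$ with $\eta>0$. For small $t$ this weight vanishes near $S$, so $\Theta(0+)=0$ by Step~3. Since $\theta>1/2$, \eqref{NW} gives $\cN[W]\leq Ct^{-\theta}(\psi\rho_\eta)^{-2}$. By \eqref{N}, \eqref{split} and \eqref{z1}, we have $\Theta'\leq Ct^{2\delta-1}\Theta+C$. Hence $\Theta\leq Ct$, and letting $\eta\to0$ we get
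\begin{equation}\label{first}
\psi^k\rho^k\zeta_+\leq Ct .
\end{equation}

Next take $W=\psi^m\rho^ke^{\lambda s}$ with $m\delta\geq\nu+k+1$. The first two terms on the right of \eqref{NW} add up to at most $5k^2/(\sqrt t\,\rho)$. If $\rho\geq10k^2\sqrt t$, this is at most $1/(2t)$. If $\rho<10k^2\sqrt t$ and $t$ is small, then $\dist(x,S)<R\sqrt t$ with $R=R(N,k)$. In that case $(s-\alpha,y)$ lies at least $\alpha/2$ downstream of a nearest point of $S$. So \eqref{b} and \eqref{near} give
\[
b\geq\frac{c_R\alpha}{4t}.
\]
Choose $\lambda=20k^2/(c_R\alpha)$. In both cases $\cN[W]\leq1/(2t)+Ct^{-\theta}\psi^{-2}$, and therefore, for small $t$,
\[
\Theta'\leq\Bigl(\frac1{2t}+Ct^{2\delta-1}\Bigr)\Theta+Ct^k .
\]
By \eqref{first}, $t^{-1/2}\Theta(t)\to0$ as $t\to0$. Gronwall's lemma, applied to $t^{-1/2}\Theta$, gives $\Theta\leq Ct^{k+1}$. Since $\rho^k\geq t^{k/2}$, it follows that $\psi^m\zeta_+\to0$ uniformly.

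\medskip\noindent
\textit{Step 5: Spatial infinity.}
Let $X=\bigl(4g^2+(s-2g)^2\bigr)^{1/2}$. This function is comparable to $g(y)+|s|$, and $X_s>0$ only where $s>2g$. Hence
\[
\frac{|\nabla X|^2}{X^2}+\frac{|\Delta X|}X\leq C\langle y\rangle^2,\qquad b\,\frac{X_s}X\leq Ct^{-\theta}.
\]
By \eqref{z1}, $\zeta\leq Ct^{-\nu}X^{j-2}$ for some $j>2$. For $\eta>0$ take
\[
W=\psi^kX^{-j}e^{-Kt|y|^2},\qquad\psi=(1-\eta X)_+ .
\]
This weight has compact support, so $\Theta(0+)=0$ by Step~4. Using $\eta X\leq1$ on the support, we find
\[
\cN[W]\leq C_2\bigl(t^{-\theta}+|y|^2\bigr)-K|y|^2+2dKt+12K^2t^2|y|^2+\frac{C\eta X\langle y\rangle^2}{t^\theta\psi^2},
\]
where $C_2$ and $C$ do not depend on $\alpha$, $\eta$ or $K$. Let $K=2C_2$, and reduce $T_0$ so that $12K^2T_0^2\leq C_2$. The terms before the last one then add up to at most $Ct^{-\theta}$. We estimate the last term by \eqref{split}, with $\psi/\langle y\rangle$ in place of $\psi$. Since $\langle y\rangle^k\leq CX$, this gives
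\[
\Theta'\leq Ct^{2\delta-1}\bigl(\Theta+\eta X^{1-j}\langle y\rangle^kt^{k\delta}\zeta\bigr)\leq Ct^{2\delta-1}(\Theta+\eta).
\]
Thus $\Theta\leq C\eta$ on $(0,T_0]$. Letting $\eta\to0$, we conclude that $\zeta\leq0$ there. \qed

\subsection{Existence}

We prove Theorem~\ref{main}(iii). Let $(S,\mu)$ be admissible, and put $g(y)=Le^{A|y|^2}$ with the constants from (A2). Then $S\subset\{s<g(y)\}$. Let $\mathcal K_n$ be an exhaustion of $\R^N\setminus S$ by compact sets, and let $(x^i)$ be a dense sequence in $S$. Put
\[
\mu_n=\mu|_{\mathcal K_n}+n\sum_{i\leq n}\delta_{x^i},
\]
omitting the sum if $S=\emptyset$. Mollify $\mu_n$ and its restriction to $\{s\geq g(y)\}$ at scale $1/n$. Let $u_n$ and $v_n$ be the bounded solutions with these two data. Then $w_n=u_n-v_n\geq0$. Moreover, $w_n(0)$ is supported in $\{s\leq G(y)\}$, where $G(y)=(Le^{2A}+1)e^{2A|y|^2}$. All constants below are independent of $n$.

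\medskip\noindent
\textit{Step 1: Estimate of $v_n$.}
Fix $\vf\in C_c^\infty((-2,2)\times B_2)$ with $0\leq\vf\leq1$ and $\vf=1$ on $[-1,1]\times B_1$. The function
\[
J_n(t)=\sup_{\sigma\geq1,\ y_0\in\R^d}\ \sigma^{-q'}\int v_n(s,y,t)\,\vf(s/\sigma,y-y_0)\ud x
\]
is continuous. Summing (A2) over dyadic boxes gives $J_n(0)\leq J=J(N,q,A)$. Suppose that $J_n\leq2J$ on $[0,\tau]$, where $\tau\leq1$. Then $\hat v=\sigma^{-a}v_n(\sigma s,y_0+y,t)$ solves \eqref{eqe} and has mass at most $CJ$ in $(-3,3)\times B_3$. Lemma~\ref{smooth} gives $\frac{\mathrm d}{\mathrm dt}\int\hat v\vf\leq Ct^{-\theta}$. Hence
\[
J_n(\tau)\leq J+C(N,q,A)\tau^{1-\theta}.
\]
By continuity, $J_n\leq2J$ on $[0,T]$ for some $T=T(N,q,A)\in(0,1]$. We also require $16Aq'T<1$.

\medskip\noindent
\textit{Step 2: Estimate of $w_n$.}
We have $\cH w_n=\partial_s(u_n^q-v_n^q)$ and $u_n^q-v_n^q\geq w_n^q$. Fix an integer $m\geq2q'$. Choose $\phi$ with $\phi=0$ on $(-\infty,1]$, $\phi=1$ on $[2,\infty)$ and $\phi'=\xi^m$, where $\xi\geq0$ is smooth. Put
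\[
\Psi=\phi\bigl(s/G(y)\bigr)\Gamma(y,t),\qquad\Gamma=(2T-t)^{-d/2}e^{-|y|^2/(4(2T-t))}.
\]
Since $\Gamma_t+\Delta\Gamma=0$, Young's inequality gives, for $t\leq T$,
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int w_n\Psi&\leq\int_{\{G\leq s\leq2G\}}\bigl(C\langle y\rangle^2\xi^{m-1}w_n-G^{-1}\xi^mw_n^q\bigr)\Gamma\ud x\\
&\leq C\int_{\R^d}\langle y\rangle^{2q'}G^{q'}\Gamma\ud y\leq C .
\end{align*}
Here $\xi=\xi(s/G)$, and the last bound follows from $16Aq'T<1$. At $t=0$ we have $\int w_n\Psi=0$.

\medskip\noindent
\textit{Step 3: Passage to the limit.}
By Steps 1 and 2, $u_n(t)$ is bounded in $L^1_{\rm loc}(\{s>2G\})$, uniformly for $t\leq T$. Lemma~\ref{down} with large $\sigma$ shows that $u_n$ is locally bounded in $\R^N\times(0,T]$. A subsequence therefore converges to a nonnegative solution $u$.

Lemma~\ref{lower}, applied to $u_n$ with $t_0=0$, shows that $u$ satisfies \eqref{near} at every point of $S$. Hence $\int_Ou(t)\to\infty$ for every open $O$ that meets $S$.

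Now let $x_0\notin S$. By (A1), there is $0\leq\psi\in C_c^\infty(\R^N\setminus S)$ with $\psi(x_0)>0$ and $\psi_s\geq0$ for $s\leq3G(y)$. By Young's inequality and Lemma~\ref{smooth},
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int u_ne^s\psi^m&\leq\int e^s\bigl(C\psi^{m-2}u_n-\psi^mu_n^q\bigr)+C\int_{\supp\psi\cap\{s\geq3G\}}u_n^q\\
&\leq Ct^{-\theta}.
\end{align*}
So $u_n(t)$ is bounded in $L^1_{\rm loc}(\R^N\setminus S)$, uniformly for $t\leq T$. Using Lemma~\ref{smooth} again, we get
\[
\Bigl|\int u_n(t)\vf-\int u_n(0)\vf\Bigr|\leq C_\vf t^{1-\theta}\qquad\text{for }\vf\in C_c^\infty(\R^N\setminus S).
\]
Let $n\to\infty$ and then $t\to0$. It follows that $u$ has trace $(S,\mu)$. \qed

\subsection{Proof of Corollary \ref{cor}}

If $u$ has trace $(S,\mu)$, then $u_\lambda$ has trace $(\lambda^{-1}S,\lambda^{a-N}\mu(\lambda\,\cdot))$. Thus the trace of a self-similar solution is scale invariant, and (A2) forces $(1,0)\notin S$.

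Conversely, let $(S,\mu)$ be as in the corollary. For some $r>0$, the closure of $\Pi_r(1,0)$ does not meet $S$. If $\sigma\geq(1+|y|)/r$, then $\Pi_1(\sigma,y)\subset\sigma\Pi_r(1,0)$. The last set does not meet $S$ and has measure at most $C\sigma^{N-a}$. Since $d<2a$, we have $N-a<q'$, so the pair is admissible. Let $u$ be the corresponding solution. All the $u_\lambda$ have the same trace. By Theorem~\ref{main}(ii), they fit together into one global solution, which is self-similar and is the only nonnegative solution with this trace. \qed

\section{Proof of nonuniqueness}\label{sec:non}

We prove Theorem~\ref{non}. Now $2a\leq d$. Let $v(y,t)$, $0<t<T$, be the solution of $v_t-\Delta v=v^q$ given by Lemma~\ref{fujita} in the Appendix.

\subsection{The first solution}

Let $u^{(k)}$ be the bounded solution whose datum is $u_0$ truncated at the levels $\pm k$. Following \cite{ZPKC}, we compare it with $\pm e^{t\Delta}\min\{k,C|y|^{-a}\}$, which solve \eqref{eq}. We also use the stationary supersolution $\min\{k,Cs_+^{-a}\}$, where $C^{q-1}\geq a$. This gives
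\begin{equation}\label{u0}
|u^{(k)}|\leq C(\sqrt t+s_+)^{-a}.
\end{equation}
By the $L^1$-contraction, $\|u^{(j)}(t)-u^{(k)}(t)\|_1\leq\|(|u_0|-k)_+\|_1$ for $j>k$, and the right side tends to zero as $k\to\infty$. Hence $u^{(k)}$ converges to a solution $u^0$ that obeys \eqref{u0} and attains $u_0$ in $L^1_{\rm loc}$. It is nonnegative if $u_0\geq0$. For data \eqref{hom}, scaling only changes the truncation level, so $u^0$ is self-similar.

\subsection{Barriers}

We look for $u=u^0+\zeta_s$, where $\zeta_s\geq0$ and
\begin{equation}\label{HJ}
\cH\zeta=H(\zeta_s),\qquad H(p)=F(u^0+p)-F(u^0).
\end{equation}
Let $E_0(s)=(s_+/q')^{q'}$ and $E(\cdot,t)=e^{t\partial_s^2}E_0$. Then $(E_0')^q=E_0$, and Jensen's inequality gives $(E_s)^q\leq E$. For $K\geq1$, put
\[
\underline\zeta=E_0(s-K\sqrt t)\,v(y,t),\qquad\overline\zeta=E(s+K\sqrt t,t)\,v(y,t).
\]
Since $E_0$ is convex and nondecreasing, $\underline\zeta\leq\overline\zeta$. The equation for $v$ gives
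\begin{equation}\label{bar}
\cH\overline\zeta\geq(\overline\zeta_s)^q+\frac K{2\sqrt t}\,\overline\zeta_s,\qquad
\cH\underline\zeta\leq(\underline\zeta_s)^q-\frac K{2\sqrt t}\,\underline\zeta_s,
\end{equation}
the second inequality holding where $\underline\zeta>0$.

Let $p$ denote $\underline\zeta_s$ or $\overline\zeta_s$. We claim that, for large $K$,
\begin{equation}\label{err}
|H(p)-p^q|\leq\frac K{2\sqrt t}\,p .
\end{equation}
If $q>3$, then $u^0=0$ and there is nothing to prove. If $q\leq2$, the left side is at most $q|u^0|^{q-1}p\leq Ct^{-1/2}p$. If $2<q\leq3$, it is at most $C(|u^0|^{q-1}+|u^0|p^{q-2})p$. In this case $1/2\leq a<1$ and $p\leq CK^a(\sqrt t+s_+)^at^{-a}$. By \eqref{u0},
\[
|u^0|p^{q-2}\leq CK^{1-a}(\sqrt t+s_+)^{1-2a}t^{a-1}\leq CK^{1-a}t^{-1/2}.
\]
This proves \eqref{err}. By \eqref{bar}, $\overline\zeta$ is a supersolution of \eqref{HJ}, and $\underline\zeta$ is a subsolution where it is positive.

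\begin{lemma}\label{comp}
Let $0<\tau<t_1<T$. On $\R^N\times[\tau,t_1]$, let $\zeta_1$ be continuous and $\zeta_2\geq0$ lower semicontinuous, with $\zeta_1\leq\zeta_2$ at $t=\tau$. For $t>\tau$, let $\zeta_2$ be a classical supersolution of \eqref{HJ}, and let $\zeta_1$ be a classical subsolution where it is positive. Assume that
\[
\partial_s\zeta_2\geq0,\qquad\zeta_1\leq C(1+|s|)^{q'},\qquad\partial_s\zeta_1\leq C(1+|s|)^a .
\]
Then $\zeta_1\leq\zeta_2$.
\end{lemma}

\begin{proof}
Let $\Psi=e^{\Lambda t}(1+|x|^2)^{q'}$. If the claim fails, then for small $\eta>0$ the function $\zeta_1-\zeta_2-\eta\Psi$ has a positive maximum at some time $t>\tau$. At this point, with $p_i=\partial_s\zeta_i$,
\[
p_1-p_2=\eta\Psi_s,\qquad\eta\cH\Psi\leq H(p_1)-H(p_2).
\]
The right side is nonpositive unless $0\leq p_2<p_1$. In that case it is at most $C(1+|s|)\eta|\Psi_s|\leq C\eta\Psi$. Since $\cH\Psi\geq(\Lambda-C)\Psi$, we reach a contradiction for large $\Lambda$.
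\end{proof}

\subsection{The second solution}

For $\tau,M>0$, let $u^{\tau,M}\geq u^0$ be the bounded solution of \eqref{eq} for $t>\tau$ with datum $u^0(\tau)+\min\{\underline\zeta_s(\tau),M\}$. Define
\begin{align*}
\zeta^{\tau,M}(t)={}&e^{(t-\tau)\Delta}\int_{-\infty}^s\min\{\underline\zeta_s(\xi,y,\tau),M\}\ud\xi\\
&+\int_\tau^te^{(t-t')\Delta}\bigl(F(u^{\tau,M})-F(u^0)\bigr)(t')\ud t'.
\end{align*}
By Duhamel's formula, $\partial_s\zeta^{\tau,M}=u^{\tau,M}-u^0$. So $\zeta^{\tau,M}$ is a nonnegative solution of \eqref{HJ}, and it is nondecreasing in $s$ and in $M$. Lemma~\ref{comp} gives $\zeta^{\tau,M}\leq\overline\zeta$.

Adding a local potential of $u^0$ to $\zeta^{\tau,M}$, we obtain a potential of $u^{\tau,M}$. By Lemma~\ref{bern}, the functions $u^{\tau,M}$ are therefore bounded on compact sets, uniformly in $M$ and $\tau$, as long as $t-\tau$ stays away from zero. Hence the limits below are classical solutions.

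Let $\zeta^\tau=\lim_{M\to\infty}\zeta^{\tau,M}$. This function is lower semicontinuous and equals $\underline\zeta$ at $t=\tau$. Lemma~\ref{comp} gives $\underline\zeta\leq\zeta^\tau$. If $\tau'<\tau$, then $\zeta^{\tau,M}\leq\underline\zeta\leq\zeta^{\tau'}$ at $t=\tau$, and the same lemma gives $\zeta^\tau\leq\zeta^{\tau'}$. Thus $\zeta=\lim_{\tau\to0}\zeta^\tau$ exists, and
\[
\underline\zeta\leq\zeta\leq\overline\zeta,\qquad\zeta_s\geq0 .
\]
The function $u=u^0+\zeta_s$ solves \eqref{eq}. Since $\underline\zeta$ grows superlinearly in $s$, the function $u(\cdot,t)$ is unbounded. In particular $u\neq u^0$. On the other hand, for every $R$,
\[
\int_{[-R,R]\times B_R}|u-u^0|(t)\ud x\leq E(R+K\sqrt t,t)\int_{B_R}v(y,t)\ud y\to0\qquad\text{as }t\to0 .
\]
So $u$ attains the datum $u_0$.

Finally, let $q>q_*$ and let $u_0$ have the form \eqref{hom}. Then $T=\infty$, and $u^0$ and $v$ are self-similar. The scaling $\zeta\mapsto\lambda^{a-1}\zeta(\lambda x,\lambda^2t)$ fixes $\underline\zeta$ and sends $\zeta^{\tau,M}$ to $\zeta^{\tau/\lambda^2,\lambda^aM}$. It therefore fixes $\zeta$, and $u$ is self-similar. \qed

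\appendix

\section{Bounded solutions and the semilinear heat equation}

We have used the following standard facts about \eqref{eqe} with fixed $\ve$; see \cite{LSU,EZ91}. A bounded datum has a unique bounded solution. It is global, classical for $t>0$, and satisfies Duhamel's formula. Bounded solutions obey the comparison principle and the $L^1$-contraction. For a nonzero datum $0\leq w_0\in C_c^\infty$, the solution is positive and has Gaussian decay. Locally bounded families of solutions are precompact in $C^{2,1}_{\rm loc}$.

\begin{lemma}\label{fujita}
Let $d\geq1$ and $q\geq1+2/d$. For some $T>0$, the equation $v_t-\Delta v=v^q$ has a positive classical solution in $\R^d\times(0,T)$ such that
\[
v\leq Ct^{-a},\qquad v(t)\to0\quad\text{in }L^1_{\rm loc}(\R^d)\text{ as }t\to0 .
\]
If $q>1+2/d$, one can take $T=\infty$ and $v=t^{-a}V(y/\sqrt t)$.
\end{lemma}

\begin{proof}
\textit{Case 1: $q>1+2/d$.}
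Haraux and Weissler \cite{HW82} proved the following. If $q>1+2/n$ and $(n-2)q<n+2$, then the equation has a solution $t^{-a}V(y/\sqrt t)$ in $\R^n\times(0,\infty)$, where $V$ is positive, bounded and rapidly decreasing. Its mass is $Ct^{n/2-a}$, which tends to zero. Let $n\leq d$ be the smallest positive integer with $q>1+2/n$. If $n\geq3$, then $q\leq1+2/(n-1)<(n+2)/(n-2)$. So their theorem applies, and we regard the solution as a function on $\R^d$ that depends on $n$ coordinates.

\medskip\noindent
\textit{Case 2: $q=1+2/d$.}
This is contained in \cite[Theorem 1.1]{T26}. We include a short proof of what we need. For $0<\tau<1$, solve the equation for $t>\tau$ with datum $m_0(4\pi\tau)^{-d/2}e^{-|y|^2/(4\tau)}$. The mass $m(t)=\int v$ is increasing. As long as
\begin{equation}\label{boot}
t\|v(t)\|_\infty^{q-1}\leq\tfrac12,
\end{equation}
we have $v(t)\leq\sqrt2\,e^{(t-t')\Delta}v(t')$ with $t'=\max\{\tau,t/2\}$. This gives $\|v(t)\|_\infty\leq Cm(t)t^{-d/2}$. So there is $m_1=m_1(d)>0$ such that \eqref{boot} persists while $m(t)\leq m_1$. By continuous dependence, we can choose $m_0$ so that $m(1)=m_1$.

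By \eqref{boot}, the moment $I=\int|y|^2v$ satisfies $I'\leq2dm+I/(2t)$. Since $I(\tau)=2d\tau m_0$, it follows that $I\leq4dtm$. Thus at least half of the mass lies in $\{|y|^2\leq8dt\}$. H\"older's inequality gives $m'\geq cm^q/t$, and hence
\[
m(t)\leq C\bigl(\log(1/t)\bigr)^{-a}.
\]
These bounds do not depend on $\tau$. Along a sequence $\tau\to0$, the solutions converge to a solution on $(0,1]$ that satisfies \eqref{boot}, is nonzero at $t=1$, and has mass tending to zero as $t\to0$. It is positive, by the strong maximum principle and the uniqueness of bounded solutions.
\end{proof}

\end{document}
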